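\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\usepackage[margin=1.15in]{geometry}

\renewcommand\theenumi{\alph{enumi}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Ad}{\operatorname{Ad}}
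\newcommand{\ad}{\operatorname{ad}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\eps}{\epsilon}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\hh}{\tfrac12}

\begin{document}

\title[Morse stratification of gauged maps]{Heat flow and Morse
stratification for gauged holomorphic maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the heat flow on gauged holomorphic maps from a closed
Riemann surface to a compact K\"ahler Hamiltonian manifold converges,
without passing to subsequences or changing gauge, even when spheres
bubble off.  The resulting Morse stratification is the
Harder-Narasimhan stratification for Mundet stability.  The limit,
together with the bubble points and the energy lost at each, is the
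graded object of an iterated filtration of the initial map.  The proof
rests on a global gradient inequality with the optimal exponent.  For
targets convex at infinity it removes the analyticity and asphericity
hypotheses from a theorem of Trautwein, and answers his question on
the smoothness of the limit.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

In this paper we construct the Morse stratification of the space of
gauged holomorphic maps from a closed Riemann surface to a compact
K\"ahler manifold with Hamiltonian group action, and show that it
agrees with the stratification by Harder-Narasimhan type.  When the
target is a point this is the conjecture of Atiyah-Bott \cite{AB}
proved by Daskalopoulos \cite{Da} and R{\aa}de \cite{Ra}.  Higgs
bundles were treated by Wilkin \cite{Wi} and rank two stable pairs by
Wentworth-Wilkin \cite{WW}.  For non-linear targets the problem was
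left open by Venugopalan \cite[Section 1]{Ve}.  She showed that the
heat flow exists for all time and converges along a subsequence,
modulo gauge transformations and sphere bubbling, and that the limit
is unique under a low energy assumption which prevents bubbling.
Trautwein \cite{Tr} proved convergence, and drew the consequences for
stability, under two hypotheses: the metric and the moment map are
real analytic, and the target contains no holomorphic spheres.  The
second hypothesis excludes every compact target on which the group
acts non-trivially \cite[Remark 1.4]{Tr}.  Here we remove both.

To describe the flow, let $K$ be a compact connected Lie group with
complexification $G$.  Fix an invariant inner product on its Lie
algebra $\fk$, a Cartan subalgebra $\ft$ and a closed Weyl chamber
$\ft_+$, and let $\tau:\fk\to\ft_+$ send an element to its conjugate
in the chamber.  Let $(X,\omega,J)$ be a connected K\"ahler manifold
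with a holomorphic $G$-action whose restriction to $K$ is Hamiltonian,
with equivariant moment map $\Phi:X\to\fk$.  Let $P\to C$ be a
principal $K$-bundle over a closed connected Riemann surface with a
metric.  After rescaling $\omega$, $\Phi$ and time we may assume that
$C$ has area one.  A {\em gauged map} is a smooth pair $p=(A,u)$ of a
connection on $P$ and a section of $P(X)=P\times_KX$.  Let $\cH$ be
the space of those with $\dbar_Au=0$, with the $C^\infty$ topology.
It carries actions of the gauge group $\cK$ and the complex gauge
group $\cG$.  Writing $\|\cdot\|$ for the $L^2$ norm, set
$$ m(p)=*F_A+\Phi(u),\quad f(p)=\hh\|m(p)\|^2,\quad
E(p)=\hh\bigl(\|F_A\|^2+\|d_Au\|^2+\|\Phi(u)\|^2\bigr).$$
The zeros of $f$ in $\cH$ are the {\em symplectic vortices}, $E$ is
the {\em energy}, and the {\em heat flow} is the negative $L^2$
gradient flow of $f$ on $\cH$.  Our main estimate holds on the entire
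set of gauged maps of bounded energy.

\begin{theorem}[Gradient inequality] \label{ineq}
Let $X_0\subset X$ be compact and $K$-invariant, and let $E_0>0$.
There are a finite set $\cB\subset\ft$ and a constant $c$ with the
following property.  For every gauged map $p$, holomorphic or not,
with values in $X_0$ and $E(p)\le E_0$, there exists $\nu\in\cB$ with
\begin{equation} \label{loj}
\bigl|f(p)-\hh|\nu|^2\bigr|+\|\tau(m(p))-\nu\|^2
\le c\,\|\nabla f(p)\|^{4/3}.
\end{equation}
\end{theorem}

The limits of flow lines are objects of the following kind.

\begin{definition} {\rm (Ideal gauged maps)}
An {\em ideal gauged map} $(A,u,\delta)$ consists of
\begin{enumerate}
\item {\rm (Principal part)} a pair $(A,u)$ obtained from an element
  of $\cH$ by a gauge transformation of Sobolev class $H^2$; and
\item {\rm (Bubbling divisor)} a finite sum $\delta$ of positive point
  masses on $C$.
\end{enumerate}
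Its {\em area measure} is $\Omega(A,u)+\delta$, where
$\Omega(A,u)=\bigl(\hh|d_Au|^2-\lan\Phi(u),*F_A\ran\bigr)\vol_C$.  The
distance $\dist$ between two ideal gauged maps is the sum of the $L^2$
distances between the connections and between the sections, and the
distance between the area measures in the dual of $C^1(C)$.  {\em Gauge
equivalence} of ideal gauged maps refers to transformations of class
$H^2$, acting trivially on $\delta$.
\end{definition}

Following \cite{Tr} we call $X$ {\em convex at infinity} if $\Phi$ is
proper and there is a proper invariant function $\rho:X\to[0,\infty)$
which, outside a compact set, is plurisubharmonic and satisfies
$\lan\nabla\rho,\nabla|\Phi|^2\ran\ge0$.  Compact targets are
included.

\begin{theorem}[Convergence] \label{conv}
Suppose that $X$ is convex at infinity and let $p_t=(A_t,u_t)$ be the
heat flow starting at $p\in\cH$.  There is an ideal gauged map
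$p_\infty=(A_\infty,u_\infty,\delta)$, whose principal part is a
critical point of $f$, with the following properties.
\begin{enumerate}
\item {\rm (Rate)} As $t\to\infty$ we have
  $f(p_t)-f(A_\infty,u_\infty)=O(t^{-2})$ and
  $$\dist(p_t,p_\infty)+\|A_t-A_\infty\|_{H^1}=O(t^{-1/2}).$$
\item {\rm (Smooth convergence)} $p_t$ converges to
  $(A_\infty,u_\infty)$ in $C^\infty$ on compact sets disjoint from
  the support of $\delta$.  If $X$ has no non-constant holomorphic
  spheres then $\delta=0$.
\end{enumerate}
\end{theorem}

In particular the limit in Trautwein's theorem is smooth and
analyticity is not needed; these points were raised in \cite[Remarks
1.2, 1.3]{Tr}.

Now let $X$ be compact.  The section $m(A_\infty,u_\infty)$ is
parallel, so it is everywhere conjugate to a single $\nu\in\ft_+$.
The {\em Morse stratum} $\cH_\nu$ is the set of initial conditions
which give $\nu$.  On the holomorphic side, a {\em filtration} of $p$
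of type $\nu$ is a holomorphic reduction to the parabolic subgroup
defined by $\nu$, viewed as a section $\eta$ of $P(\fk)$ conjugate to
$\nu$.  It has an {\em associated graded} ideal gauged map
$\gr_\eta p=\lim_{s\to\infty}e^{-is\eta}p$ and a {\em weight}
$w(\eta)$; see Section \ref{filt}.  Up to sign $w$ is the weight used
by Mundet \cite{Mu}, and $p$ is {\em semistable} if $w(\eta)\le0$ for
all filtrations.

\begin{theorem}[Morse strata are Harder-Narasimhan strata] \label{strat}
Let $X$ be compact.
\begin{enumerate}
\item {\rm (Harder-Narasimhan filtration)} If $p\in\cH_\nu$ then
  $\inf_{g\in\cG}\|m(gp)\|=|\nu|$, and $w(\eta)\le|\nu|\,\|\eta\|$ for
  all filtrations $\eta$.  Exactly one filtration satisfies
  $w(\eta)=\|\eta\|^2=|\nu|^2$, and it has type $\nu$.  In particular
  $\cH_0$ is the semistable locus.
\item {\rm (Stratification)} The sets $\cH_\nu$ are $\cG$-invariant
  and locally closed, and only finitely many meet any set of bounded
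  energy.  If $\cH_\mu$ meets the closure of $\cH_\nu$ then
  $\lan\mu,\nu\ran\ge|\nu|^2$.
\item {\rm (The limit map)} The gauge equivalence class of $p_\infty$
  depends only on the orbit $\cG p$, and is continuous in
  $p\in\cH_\nu$.  Every sequence minimizing $f$ in $\cG p$ converges
  to $p_\infty$ modulo gauge equivalence.
\end{enumerate}
\end{theorem}

\begin{theorem}[The limit is the graded object] \label{graded}
Let $X$ be compact and $p\in\cH$.  There exist $r\le\rank K$, elements
$p=p^0,\ldots,p^r$ of $\cH$, and filtrations $\eta_j$ of $p^{j-1}$
with $\gr_{\eta_j}p^{j-1}=(p^j,\delta_j)$, such that the following
hold.  If $p$ is not semistable then $\eta_1$ is its Harder-Narasimhan
filtration, and all other $\eta_j$ have weight zero.  The orbit
$\cG p^r$ contains a critical point $p'$ of $f$, and $p_\infty$ is
gauge equivalent to $(p',\delta_1+\cdots+\delta_r)$.
\end{theorem}

\begin{example} {\rm (Maps to the projective line)}
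Let $K=U(1)$ rotate the round sphere $X=\C\cup\{\infty\}$ of area
$\pi$, with $\Phi(x)=\hh|x|^2/(1+|x|^2)$.  Let $P$ and $A$ be trivial.
\begin{enumerate}
\item {\rm (Sharpness)} If $u$ is a constant in $\C^\times$ then the
  flow is the equation $\dot u=-\Phi(u)u$.  Hence
  $|u_t|\sim t^{-1/2}$, $f\sim t^{-2}/8$ and
  $\|\nabla f\|\sim t^{-3/2}/2$.  The exponents in Theorems \ref{ineq}
  and \ref{conv} are therefore optimal.
\item {\rm (Bubbling)} If $u$ is a non-constant meromorphic function
  then $f(A,e^{-s}u)\to0$ as $s\to\infty$.  By Theorem \ref{strat} (c)
  the limit of the flow is the vortex $(A,0)$, with bubbling divisor
  $\pi$ times the divisor of poles of $u$.
\end{enumerate}
\end{example}

The gradient inequalities in \cite{Ra}, \cite{Wi}, \cite{Tr} are
obtained by the method of Simon \cite{Si}.  They hold near a critical
point in a strong topology, and a bubbling flow line does not stay in
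such a neighborhood.  Our proof makes no reference to a critical
point.  We approximate $m(p)$ by a combination of sections whose
conjugacy classes are the generators of a fixed fan, and show that the
pairing of $m(p)$ with each of them is quantized up to a quadratic
error.  The only information about $d_Au$ which enters is its $L^2$
norm.

In finite dimensions the stratification is due to Kirwan \cite{Ki} and
Ness \cite{Ns}, and the convergence of the flow to Duistermaat; see
Lerman \cite{Le} and Georgoulas-Robbin-Salamon \cite{GRS}.  The
exponent in \eqref{loj} was found by Neeman \cite{Ne} for linear torus
actions, and our reduction to finitely many directions is in the
spirit of his argument.  Explicit rates also appear in Woodward
\cite[Appendix A]{Wo}.  That finite length controls the bubble points
is an idea of Topping \cite{To} for the harmonic map flow.  Optimal
destabilizing vectors were studied by Bruasse-Teleman \cite{BT}, and
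were obtained from gradient flows by Chen-Sun \cite{CS} and Trautwein
\cite{Tr}.  For algebraic targets, Halpern-Leistner and Fernandez
Herrero \cite{HLH} constructed Harder-Narasimhan stratifications of
the stack of gauged maps by algebraic methods.  We remark that an
ideal gauged map records only the position and the total area of each
bubble tree; we make no claim about convergence of the individual
spheres.

\section{A gradient inequality for the vortex functional}

In this section we prove Theorem \ref{ineq}.  We write
$\lan\cdot,\cdot\ran$ for pointwise and $(\cdot,\cdot)$ for $L^2$
inner products.

\subsection{Gauged maps and the heat flow}

We begin with some standard formulas; see \cite{CGS}, \cite[Section
2]{Tr}.  Let $L_x:\fk\to T_xX$ be the infinitesimal action, with signs
chosen so that $\nabla\lan\Phi,\xi\ran=JL_x\xi$.  For
$\xi\in\Omega^0(C,P(\fk))$ put
$$\cL_p\xi=(-d_A\xi,L_u\xi),\qquad
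\Delta_p=\cL_p^*\cL_p=d_A^*d_A+L_u^*L_u.$$
The infinitesimal action of $i\xi$ is
$J\cL_p\xi=(-*d_A\xi,JL_u\xi)$.  This is the gradient of $(m,\xi)$,
and the derivative of $m$ in this direction is $\Delta_p\xi$.  Thus
$\nabla f=J\cL m$, and along the heat flow
\begin{equation} \label{flow}
\partial_tA=*d_Am,\qquad \partial_tu=-JL_um,\qquad
\partial_tm=-\Delta m.
\end{equation}
Integrating $\Delta\zeta$ along the path $e^{is\zeta}p$ gives the
pointwise identity
\begin{equation} \label{convex}
\lan m(e^{i\zeta}p)-m(p),\zeta\ran
=\hh d^*d|\zeta|^2+\int_0^1|\cL_{e^{is\zeta}p}\zeta|^2\,ds.
\end{equation}

For $p\in\cH$ one has $E=f+\int_C\Omega$, and locally
$\Omega=u^*\omega-d\lan\Phi(u),A\ran$.  So along any path in $\cH$
\begin{equation} \label{varomega}
\partial_t\Omega=d\bigl(\omega(\partial_tu,d_Au)
-\lan\Phi(u),\partial_tA\ran\bigr).
\end{equation}
For the path $e^{is\zeta}p$ the one-form in \eqref{varomega} equals
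$*d\lan\Phi(u),\zeta\ran$, since $Jd_Au=-*d_Au$.  Hence
\begin{equation} \label{potential}
\Omega(e^{i\zeta}p)-\Omega(p)=d*d\psi,\qquad
\psi=\int_0^1\lan\Phi(e^{is\zeta}u),\zeta\ran\,ds.
\end{equation}
In particular $E-f$ is constant along paths in $\cH$ and on
$\cG$-orbits.

\begin{theorem} \label{exist}
{\rm (Long-time existence, \cite[Theorem 1.1]{Ve}, \cite[Theorem A,
Lemma 2.5]{Tr})} If $X$ is convex at infinity then every $p\in\cH$ is
the initial value of a unique smooth solution $p_t\in\cH$, $t\ge0$, of
the heat flow.  The sections $u_t$ take values in a compact invariant
set independent of $t$.
\end{theorem}

Write $m_t=m(p_t)$.  Then $p_t=g_tp$, where $g_t\in\cG$ solves
$(\partial_tg_t)g_t^{-1}=-im_t$ with $g_0=1$.

\subsection{Preliminary estimates}

For the rest of this section gauged maps have values in $X_0$ and
energy at most $E_0$.  Constants $c$, which may change from line to
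line, do not depend on the gauged map.

\begin{lemma} \label{target} {\rm (Estimates on the target)}
\begin{enumerate}
\item There is a finite set $\cW$ of linear forms on $\ft$, containing
  the roots, such that if $\mu,\lambda\in\ft$ satisfy
  $|\chi(\mu)|\le|\chi(\lambda)|$ for all $\chi\in\cW$, then
  $|L_x\mu|\le c|L_x\lambda|$ for all $x\in X_0$.
\item For each $\nu\in\ft$ there is a finite set $S'_\nu\subset\R$
  such that $\dist(\lan\Phi(x),\nu\ran,S'_\nu)\le c|L_x\nu|^2$ for all
  $x\in X_0$.  Here $c$ depends on $\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the Peter-Weyl theorem, smooth functions can be approximated in
$C^1$ on $X_0$ by $K$-finite ones.  So there is an equivariant map
$\iota$ from $X$ to a unitary representation $V$ which is an immersion
at each point of $X_0$.  Then $|L_x\lambda|^2$ is uniformly comparable
to $\sum_\chi\chi(\lambda)^2|\iota(x)_\chi|^2$, summed over the
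weights of $V$.  This proves (a).  The function $h=\lan\Phi,\nu\ran$
is Morse-Bott, so $|h-h(x_0)|\le c|\nabla h|^2$ near each critical
point $x_0$.  Part (b) follows by compactness.
\end{proof}

\begin{lemma} \label{elliptic} {\rm (Elliptic estimate)}
For $\alpha\in\Omega^1(C,P(\fk))$,
$$\|\alpha\|_{L^4}+\|\nabla_A\alpha\|\le
c\,(\|\alpha\|+\|d_A\alpha\|+\|d_A^*\alpha\|).$$
\end{lemma}

\begin{proof}
The Weitzenb\"ock formula gives
$$\|\nabla_A\alpha\|^2\le\|d_A\alpha\|^2+\|d_A^*\alpha\|^2
+c\|\alpha\|^2+c\|F_A\|\,\|\alpha\|_{L^4}^2.$$
The Kato and Ladyzhenskaya inequalities give
$\|\alpha\|_{L^4}^2\le c\|\alpha\|(\|\alpha\|+\|\nabla_A\alpha\|)$.
Combine the two.
\end{proof}

\begin{lemma} \label{length} {\rm (Length of gradient lines)}
Let $x_t$ be a negative gradient line of a function $h$.  Suppose that
$\dist(h,S)^\theta\le c|\nabla h|$ along it, for a finite set $S$ and
some $\theta\in(0,1)$.  Then its length between times $t<t'$ is at
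most $c'(h(x_t)-h(x_{t'}))^{1-\theta}$, where $c'$ depends only on
$c,\theta,S$.
\end{lemma}

\begin{proof}
The length is $\int|dh|/|\nabla h|\le c\int\dist(h,S)^{-\theta}|dh|$.
\end{proof}

\subsection{Almost parallel reductions}

A smooth section $\eta$ of $P(\fk)$ has {\em type} $\nu\in\ft_+$ if
$\tau(\eta)=\nu$ everywhere.  Such a section reduces the structure
group of $P$ to the centralizer $K_\nu$, and accordingly
\begin{equation} \label{split}
A=B+a,\qquad d_A\eta=[a,\eta],\qquad F_A=F_B+d_Ba+\hh[a\wedge a].
\end{equation}
Here $B$ is a $K_\nu$-connection and $a$ takes values in the bundle
associated to $\fk_\nu^\perp$.

\begin{proposition} \label{quant} {\rm (Quantization)}
For each $\nu\in\ft_+$ there are a finite set $S_\nu\subset\R$ and a
constant $c$ such that every section $\eta$ of type $\nu$ satisfies
$$\dist\bigl((m(p),\eta),S_\nu\bigr)\le c\,\|\cL_p\eta\|^2.$$
\end{proposition}

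\begin{proof}
Put $r=\|\cL\eta\|$.  Since $(m,\eta)$ is bounded we may assume
$r\le1$.  We treat the two summands of $m$ separately.

Let $\fz$ be the center of $\fk_\nu$.  By \eqref{split} we have
$\|a\|\le cr$, and the $\fz$-components of the curvatures satisfy
$\int_CF_B^\fz=\int_CF_A^\fz+O(r^2)$.  The left-hand side lies in a
fixed lattice, by Chern-Weil theory for the torus
$K_\nu/[K_\nu,K_\nu]$, and the right-hand side is bounded.  Pairing
with $\nu\in\fz$ shows that $(*F_A,\eta)$ is within $cr^2$ of a finite
set.

Next let $h=\lan\Phi(u),\eta\ran:C\to\R$, with mean
$\bar h=(\Phi(u),\eta)$.  From
$$dh=\lan JL_u\eta,d_Au\ran+\lan\Phi(u),d_A\eta\ran$$
and the energy bound we get $\|dh\|_{L^1}\le cr$.  The
Poincar\'e-Sobolev inequality in dimension two gives
$\|h-\bar h\|\le cr$.  Let $s(z)\in S'_\nu$ be nearest to $h(z)$, and
let $s_0\in S'_\nu$ be nearest to $\bar h$.  By Lemma \ref{target}
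(b), $\|h-s\|_{L^1}\le cr^2$.  As $h-s$ is bounded this implies
$\|h-s\|\le cr$, and so
$$\|s-s_0\|\le2\|s-\bar h\|\le cr.$$
Because $S'_\nu$ is finite we have $|s-s_0|\le c|s-s_0|^2$ pointwise.
Therefore
$$|\bar h-s_0|\le\|h-s\|_{L^1}+c\|s-s_0\|^2\le cr^2,$$
as required.
\end{proof}

\subsection{Proof of the gradient inequality}

Put $\eps=\|\nabla f\|=\|\cL m\|$.  We include $0$ in $\cB$.  The
left-hand side of \eqref{loj} is bounded for $\nu=0$, so we may assume
that $\eps$ is smaller than any given constant.

\smallskip\noindent{\em Step 1: Smoothing.}  Let $\xi$ be the
orthogonal projection of $m$ onto the eigenspaces of $\Delta$ with
eigenvalue at most one.  It is smooth, and expansion in eigensections
gives
\begin{equation} \label{spectral}
\|m-\xi\|,\ \|\cL\xi\|,\ \|\Delta\xi\|\le\eps,\qquad
|(m-\xi,\eta)|\le\eps\|\cL\eta\|\quad\text{for all }\eta.
\end{equation}
Hence $\|d_A^*d_A\xi\|\le c\eps$.  By equivariance of $\Phi$,
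\begin{equation} \label{bracket}
*d_Ad_A\xi=[*F_A,\xi]=[m-\xi,\xi]+d\Phi(L_u\xi).
\end{equation}
The Kato and Morrey inequalities give
$\|\xi\|_{L^\infty}\le c(1+\|d_A\xi\|_{L^4})$.  So Lemma
\ref{elliptic} gives
$\|d_A\xi\|_{L^4}\le c\eps(1+\|d_A\xi\|_{L^4})$, and therefore
$\|d_A\xi\|_{L^4}\le c\eps$.  The map $\tau$ is invariant and
Lipschitz, so $|d\,\tau(\xi)|\le c|d_A\xi|$ almost everywhere.  Let
$\lambda\in\ft_+$ be the mean of $\tau(\xi)$.  By Morrey's inequality
and orthogonality,
\begin{equation} \label{close}
\sup_C|\tau(\xi)-\lambda|\le c\eps,\qquad
2f-|\lambda|^2=\|m-\xi\|^2+\|\tau(\xi)-\lambda\|^2\le c\eps^2.
\end{equation}

\smallskip\noindent{\em Step 2: Rounding.}  Fix, once and for all, a
subdivision of $\ft_+$ into finitely many simplicial cones on each of
which no $\chi\in\cW$ changes sign, and fix generators of the cones.
Write $\lambda=\sum_ja_je_j$ with $0\le a_j\le c$, where the $e_j$
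generate a cone containing $\lambda$.  Then
$|\chi(\lambda)|\ge a_j|\chi(e_j)|$ for all $j$ and $\chi\in\cW$.  Let
$$I=\{j\ |\ a_j>\eps^{2/3}\}.$$
For $j\in I$ and $\eps$ small, \eqref{close} implies that everywhere
on $C$
\begin{equation} \label{walls}
|\chi(\tau(\xi))|\ge\hh a_j|\chi(e_j)|,\qquad\chi\in\cW.
\end{equation}
Let $U_j\subset\fk$ be the open set of $\zeta$ such that
$\alpha(\tau(\zeta))\neq0$ for every root $\alpha$ with
$\alpha(e_j)\ne0$.  This is the standard slice neighborhood of the
adjoint orbit of $e_j$.  Its projection
$$\pi_j:U_j\to\Ad(K)e_j,\qquad\Ad(k)\mu\mapsto\Ad(k)e_j\quad
(\mu\in\ft_+)$$
is smooth and equivariant.  The derivative of $\pi_j$ at $\mu$
vanishes on $\fk_{e_j}$ and is multiplication by
$\alpha(e_j)/\alpha(\mu)$ on each remaining root space.  By
\eqref{walls} the section $\eta_j=\pi_j(\xi)$ is defined, has type
$e_j$, and satisfies $|d_A\eta_j|\le(2/a_j)|d_A\xi|$.  By
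\eqref{walls} and Lemma \ref{target} (a), also
$|L_u\eta_j|\le(c/a_j)|L_u\xi|$.  Thus
$$\|\cL\eta_j\|\le c\eps/a_j,\qquad
(\xi,\eta_j)=\int_C\lan\tau(\xi),e_j\ran=\lan\lambda,e_j\ran.$$
Proposition \ref{quant} and \eqref{spectral} now give
$s_j\in S_{e_j}$ with
\begin{equation} \label{near}
|\lan\lambda,e_j\ran-s_j|\le c\eps^2/a_j^2,\qquad j\in I.
\end{equation}

\smallskip\noindent{\em Step 3: The nearby critical value.}  Let
$\nu=\sum_{j\in I}b_je_j$ be the vector with $\lan\nu,e_j\ran=s_j$ for
all $j\in I$.  It is determined by the cone, the set $I$ and the
numbers $s_j$, so it belongs to a finite set $\cB$ independent of $p$.
The right-hand side of \eqref{near} is at most $c\eps^{2/3}$, and
$a_j\le\eps^{2/3}$ for $j\notin I$.  Since the $e_j$ are linearly
independent,
$$|\lambda-\nu|\le c\eps^{2/3},\qquad
|a_j-b_j|\le c\eps^{2/3}\quad(j\in I).$$
The $b_j$ range over a finite set.  So for $\eps$ small, $b_j\ne0$
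implies $a_j\ge1/c$, and for such $j$ the right-hand side of
\eqref{near} is at most $c\eps^2$.  Hence
$$\bigl||\lambda|^2-|\nu|^2\bigr|\le|\lambda-\nu|^2
+2\sum_{j\in I}|b_j|\,|\lan\lambda,e_j\ran-s_j|\le c\eps^{4/3}.$$
Together with \eqref{spectral} and \eqref{close} this proves Theorem
\ref{ineq}. \qed

\section{Convergence of the heat flow}

In this section we prove Theorem \ref{conv}.  The gradient inequality
shows that flow lines have finite length, so we first describe the
limits of such paths.

\subsection{Paths of finite length}

\begin{proposition} \label{paths} {\rm (Limits of paths)}
Let $p_t=(A_t,u_t)$, $t\ge0$, be a smooth path in $\cH$ of finite
$L^2$ length, with values in a compact invariant set $X_0$ and with
uniformly bounded curvature.  Let $(A_\infty,u_\infty)$ be its $L^2$
limit.  Suppose that $A_t\to A_\infty$ in $H^1$, and that either
$A_\infty$ is smooth or $m(A_\infty,u_\infty)$ is parallel.  Then
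$p_t$ converges to an ideal gauged map
$p_\infty=(A_\infty,u_\infty,\delta)$, and
\begin{equation} \label{distlength}
\dist(p_t,p_\infty)\le c\int_t^\infty\|\partial_sp_s\|\,ds,
\end{equation}
where $c$ depends only on a bound for the energy.  The functions
$|d_{A_t}u_t|$ are uniformly bounded on compact sets disjoint from the
support of $\delta$.  If $X_0$ contains no non-constant holomorphic
sphere then $\delta=0$.
\end{proposition}

\begin{proof}
The energy is bounded, since $f$ is bounded and $E-f$ is constant.  By
\eqref{varomega},
$$\Bigl|\frac{d}{dt}\int_C\varphi\,\Omega(p_t)\Bigr|
\le c\,\|d\varphi\|_{L^\infty}\|\partial_tp_t\|,\qquad
\varphi\in C^1(C).$$
So $\Omega(p_t)$ converges, with the bound in \eqref{distlength}.  As
$\lan\Phi(u_t),*F_{A_t}\ran$ converges in $L^1$, the measures
$\hh|d_{A_t}u_t|^2\vol_C$ converge weakly to a measure $\kappa$.  Let
$\hbar\in(0,\infty]$ be the infimum of the areas of non-constant
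holomorphic spheres in $X_0$, and let $Z$ be the finite set of points
at which $\kappa$ has mass at least $\hbar$.

The rest is the usual bubbling argument \cite[Chapter 4]{MS}.  By
Uhlenbeck \cite{Uh}, on each small disk there are Coulomb gauges in
which $A_t$ is bounded in $W^{1,4}\subset C^0$.  The gauge
transformations involved are bounded in $H^2$, so a subsequence
converges weakly.  If $|d_{A_t}u_t|$ were unbounded near
$z\notin Z$, rescaling would produce a non-constant holomorphic sphere
in $X_0$ of area at most $\kappa(\{z\})<\hbar$, which is impossible.
Thus away from $Z$ the sections $u_t$ are locally bounded in $W^{2,4}$
in these gauges, and subconverge in $C^1$.  It follows that $u_\infty$
is holomorphic away from $Z$, and that
$\kappa=\hh|d_{A_\infty}u_\infty|^2\vol_C+\delta$ with $\delta$ having
support $Z$.

Near a point of $Z$, a complex gauge transformation of class $W^{2,4}$
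makes the limiting connection trivial.  Removal of singularities then
shows that $u_\infty$ is of class $W^{2,4}$ in the limiting Coulomb
gauge.  If $A_\infty$ is smooth, so is $u_\infty$.  If $m$ is
parallel, the equations $d^*A=0$, $*F_A=m-\Phi(u)$, $d_Am=0$ and
$\dbar_Au=0$ show by bootstrapping that the limit is smooth in each of
these gauges.  The transition functions between them are then smooth,
and they define a bundle isomorphic to $P$.  So the limit is the
transform of a smooth pair by a gauge transformation of class $H^2$.
\end{proof}

\begin{remark} \label{closed} {\rm (Gauge orbits are closed)}
Suppose that $p_j$ and $k_jp_j$ converge in $L^2$ to the principal
parts of two ideal gauged maps, where the $k_j$ are gauge
transformations.  Then $k_j$ is bounded in $H^1$, and a subsequence
converges weakly and almost everywhere to a transformation relating
the two limits.  It is of class $H^2$, because it relates two
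connections of class $H^1$.
\end{remark}

\subsection{Proof of the convergence theorem}

Let $p_t$ be the flow of Theorem \ref{exist}.  Put
$\eps(t)=\|\cL m_t\|$ and $f_\infty=\lim f(p_t)$.  We may assume
$\eps(t)>0$ for all $t$, since otherwise the flow is eventually
stationary.

\smallskip\noindent{\em Step 1: Finite length.}  The energy decreases,
so Theorem \ref{ineq} applies along the flow.  By Lemma \ref{length},
\begin{equation} \label{finite}
\int_t^\infty\eps(s)\,ds\le c\,(f(p_t)-f_\infty)^{1/4},
\end{equation}
where $c$ depends only on $X_0$ and a bound for $E(p)$.  From now on
constants may depend on $p$.  As $\liminf\eps=0$, the value $f_\infty$
belongs to the finite set $\{\hh|\nu|^2\ |\ \nu\in\cB\}$.  For large
$t$ it is the element of this set nearest to $f(p_t)$.  So
$y=f(p_t)-f_\infty$ satisfies $\dot y=-\eps^2\le-y^{3/2}/c$.  Hence
$y=O(t^{-2})$, and the integral in \eqref{finite} is $O(t^{-1/2})$.

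\smallskip\noindent{\em Step 2: Convergence of the connection.}  By
\eqref{flow} we have $(\partial_t+d^*d)|m|^2\le0$, so $m_t$ and
$F_{A_t}$ are uniformly bounded.  The covariant time derivative of
$\cL m$ differs from $\cL\partial_tm$ by terms bounded pointwise by
$c|m|\,|\partial_tp|$.  Therefore
$$\eps\dot\eps\le-\|\Delta m\|^2+c\eps^2,\qquad\text{and so}\qquad
\dot\eps\le-\|\Delta m\|+c\eps.$$
Integrate from a starting time in $[t-1,t]$ and average over that
time.  This gives
\begin{equation} \label{second}
\eps(t)+\int_t^\infty\|\Delta m_s\|\,ds
\le c\int_{t-1}^\infty\eps(s)\,ds=O(t^{-1/2}).
\end{equation}
We apply Lemma \ref{elliptic} to $d_Am=-*\partial_tA$, using
\eqref{bracket} with $\xi=m$, and find
\begin{equation} \label{dm}
\|\partial_tA\|_{L^4}+\|\nabla_{A_t}\partial_tA\|
\le c\,(\eps+\|\Delta m\|).
\end{equation}
So $A_t$ converges in $L^4$.  We may then replace $\nabla_{A_t}$ by
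$\nabla_{A_0}$ in \eqref{dm}, and conclude that
$\|A_t-A_\infty\|_{H^1}=O(t^{-1/2})$.  In particular $m_t$ converges
in $L^2$ to
$$\beta:=m(A_\infty,u_\infty).$$
Since $\eps(t)\to0$ we have $d_{A_\infty}\beta=0$ and
$L_{u_\infty}\beta=0$, so the limit is critical.  Proposition
\ref{paths} now gives part (a) and the last assertion of part (b).

For later use, note that the Kato and Morrey inequalities give
$$\|m_t-\beta\|_{L^\infty}\le c\,\bigl(\|m_t-\beta\|
+\|d_{A_t}m_t\|_{L^4}+\|A_t-A_\infty\|_{L^4}\bigr).$$
By \eqref{second} and \eqref{dm} it follows that
\begin{equation} \label{uniform}
\int_n^{n+1}\|m_t-\beta\|_{L^\infty}\,dt\to0\qquad
\text{as }n\to\infty.
\end{equation}

\smallskip\noindent{\em Step 3: Smooth convergence.}  On $\cH$ the
flow may be written \cite[Lemma 2.4]{Tr}
$$\partial_tA=-d_A^*F_A-L_u^*d_Au,\qquad
\partial_tu=-d_A^*d_Au-JL_u\Phi(u).$$
We also have $\nabla_td_Au=d_A\partial_tu+L_u\partial_tA$ and
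$d_Ad_Au=L_uF_A$.  In $(\nabla_t+d_Ad_A^*+d_A^*d_A)d_Au$ the two terms
$L_ud_A^*F_A$ therefore cancel.  By the Weitzenb\"ock formula and
\eqref{flow}, the pair $v=(m,d_Au)$ satisfies
$$(\nabla_t+\nabla^*\nabla)v=R(u,v),$$
where $R$ is a smooth bundle map.  The commutators $[\nabla,\nabla]$
involve only $v$, and $[\nabla_t,\nabla]$ involves $v$ and, linearly,
$\nabla v$.  So on any region where $v,\ldots,\nabla^{k-1}v$ are
bounded (where $v$ is bounded, if $k=0$),
$$(\partial_t+d^*d)|\nabla^kv|^2
\le-2|\nabla^{k+1}v|^2+c\,(1+|\nabla^kv|^2).$$
By Proposition \ref{paths}, $v$ is locally bounded away from the
support $Z$ of $\delta$, uniformly in $t$.  For $k\ge1$ apply the
maximum principle to $\varphi^2|\nabla^kv|^2+N|\nabla^{k-1}v|^2$,
where $\varphi$ is a cutoff function and $N$ is large.  By induction
every $\nabla^kv$ is locally bounded on $C-Z$, uniformly in $t$.

The same is then true of the covariant derivatives of
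$\partial_tp=-J\cL m$.  By interpolation, for each $k$ and each
compact $C'\subset C-Z$,
$$\sup_{C'}|\nabla^k\partial_tp|\le c\,\eps^{3/4}.$$
Step 1 gives $\int_T^{2T}\eps^2=O(T^{-2})$, so
$\int_T^{2T}\eps^{3/4}=O(T^{-1/8})$ by H\"older's inequality.  Summing
over dyadic intervals shows that $\eps^{3/4}$ is integrable.  By
induction on $k$ the covariant derivatives can be replaced by
derivatives in fixed charts.  Hence $p_t$ converges in $C^k(C')$ for
every $k$, which proves part (b). \qed

\section{Identification of the limit}

In this section we prove Theorems \ref{strat} and \ref{graded}.  The
target $X$ is compact from now on.

\subsection{Filtrations and graded maps} \label{filt}

For $\nu\in\fk$ let $\fn_\nu\subset\fg$ be the sum of the positive
eigenspaces of the self-adjoint operator $\ad(i\nu)$.  Let
$Q_\nu=G_\nu\exp(\fn_\nu)$ be the corresponding parabolic subgroup.
The identification $\Ad(K)\nu=G/Q_\nu$ gives the adjoint orbit a
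complex structure and a $G$-action, which we denote by a dot.

\begin{definition} {\rm (Filtrations)}
A {\em filtration} of $p=(A,u)\in\cH$ is a section $\eta$ of some type
$\nu$ which is $A$-holomorphic as a section of $P(G/Q_\nu)$.  In the
notation of \eqref{split}, this means that $a^{0,1}$ takes values in
$\fn_\eta$.
\end{definition}

Let $\eta$ be a filtration.  The path $e^{-is\eta}p$ is a negative
gradient line of $(m,\eta)$.  Its connection is $B+a_s$, where
$a_s^{0,1}=\Ad(e^{-is\eta})a^{0,1}$ tends to zero in $C^\infty$.  In
particular the curvature and the energy are bounded.  By Proposition
\ref{quant} and Lemma \ref{length} the path has finite length.  By
Proposition \ref{paths} it has a limit
$$\gr_\eta p=(p^+,\delta^+),\qquad p^+=(B,u^+)\in\cH,\qquad
\cL_{p^+}\eta=0.$$
For almost all $z$, $u^+(z)$ is the limit of the negative gradient
line of $\lan\Phi,\eta(z)\ran$ through $u(z)$.  The {\em weight} of
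$\eta$ is
\begin{equation} \label{weight}
w(\eta)=(m(p^+),\eta)
=(m(p),\eta)-\int_0^\infty\|\cL_{e^{-is\eta}p}\eta\|^2\,ds.
\end{equation}
It is the sum of the characteristic number $(*F_B,\eta)$ of the
reduction and the constant $\lan\Phi(u^+),\eta\ran$.

\begin{lemma} \label{filtlem} {\rm (Properties of the weight)}
Let $\eta$ be a filtration of $p$.
\begin{enumerate}
\item For $g\in\cG$, the filtration $g\cdot\eta$ of $gp$ has the same
  weight as $\eta$, and the principal part of its associated graded
  lies in $\cG p^+$.  In particular
  \begin{equation} \label{mw}
  w(\eta)\le(m(gp),g\cdot\eta)\le\|m(gp)\|\,\|\eta\|.
  \end{equation}
\item For a constant $c$ depending only on $X$ and the type,
  $$\|a\|^2+\|\dist(u,u^+)\|^2\le c\,\bigl((m(p),\eta)-w(\eta)\bigr).$$
\end{enumerate}
\end{lemma}

\begin{proof}
The decomposition $G=K\exp(i\fk_\nu)\exp(\fn_\nu)$ is unique and
$K_\nu$-equivariant.  So we may write $g=ke^{i\zeta}e^n$, where
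$k\in\cK$, $[\zeta,\eta]=0$ and $n$ takes values in $\fn_\eta$.  Then
$g\cdot\eta=\Ad(k)\eta$.  Since $e^{-is\eta}e^ne^{is\eta}\to1$, the
new principal part is $ke^{i\zeta}p^+$.  Along $e^{is\zeta}p^+$ we
have $\cL\eta=0$, so $(m,\eta)$ is constant.  This proves (a).

In (b) the curvature contributes
$\int_0^\infty\|[a_s,\eta]\|^2ds\ge\|a\|^2/c$ to the right-hand side.
The moment map contributes the integral of
$\lan\Phi(u)-\Phi(u^+),\eta\ran$.  This function is at least
$\dist(u,u^+)^2/c$ almost everywhere, by Lemma \ref{target} (b) and
Lemma \ref{length}.
\end{proof}

\subsection{The Harder-Narasimhan filtration}

We recover the optimal filtration from the asymptotics of $g_t$, by
the contraction argument familiar from the Hadamard-Perron theorem.

\begin{proof}[Proof of Theorem \ref{strat} (a)]
Let $p\in\cH_\nu$, so that $\beta=m(A_\infty,u_\infty)$ is a
continuous section of $P(G/Q_\nu)$.  By \eqref{mw} every filtration
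satisfies
\begin{equation} \label{chain}
w(\eta)\le\|\eta\|\inf_{g\in\cG}\|m(gp)\|\le|\nu|\,\|\eta\|.
\end{equation}
This proves the assertion if $\nu=0$, so let $\nu\ne0$.

\smallskip\noindent{\em Step 1: Construction.}  By \eqref{uniform} the
transformations $\gamma_n=g_{n+1}g_n^{-1}$ converge uniformly to
$e^{-i\beta}$.  The element $e^{i\nu}$ fixes $\nu\in G/Q_\nu$, and its
derivative there has norm less than one for a $K$-invariant K\"ahler
metric.  So there are $\theta<1$, an integer $N$, and small closed
convex balls $D_z$ of a fixed radius about $\beta(z)$ with the
following property: for $n\ge N$, the map $\gamma_n(z)^{-1}$ sends
$D_z$ into itself with derivative of norm at most $\theta$.  It
follows that the limits
$$\eta_n=\lim_{k\to\infty}(g_ng_k^{-1})\cdot\beta,\qquad n\ge N,$$
exist uniformly and satisfy $\eta_{n+1}=\gamma_n\cdot\eta_n$.
Furthermore $\eta_n\to\beta$ uniformly, since pointwise
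$$\dist(\eta_n,\beta)\le(1-\theta)^{-1}
\sup_{k\ge n}\dist(\gamma_k^{-1}\cdot\beta,\beta).$$
The transformation $g_ng_k^{-1}$ carries $A_k$ to $A_n$, and $\beta$
is $A_\infty$-parallel.  Hence
$$\bigl\|\dbar_{A_n}\bigl((g_ng_k^{-1})\cdot\beta\bigr)\bigr\|
\le\theta^{k-n}\|\dbar_{A_k}\beta\|
\le c\,\theta^{k-n}\|A_k-A_\infty\|\to0.$$
By Weyl's lemma in local holomorphic coordinates, $\eta_n$ is
holomorphic.  Thus $\eta=g_N^{-1}\cdot\eta_N$ is a filtration of $p$
of type $\nu$, and $\eta_n=g_n\cdot\eta$.

\smallskip\noindent{\em Step 2: The weight.}  We claim that
$w(\eta)=|\nu|^2$.  The reductions $\eta_n$ are homotopic to $\beta$,
so their characteristic number is $(*F_{A_\infty},\beta)$.  By Lemma
\ref{filtlem} (a) the constant $\lan\Phi(u_n^+),\eta_n\ran$ is then
independent of $n$.  We must show that it equals the constant
$\lan\Phi(u_\infty),\beta\ran$.

Choose $z\in C$ outside the support of $\delta$, such that each
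$u_n^+(z)$ is the limit of the gradient line through $u_n(z)$.
Trivialize $P_z$ so that $\beta(z)=\nu$, and choose $k_n\to1$ in $K$
with $\Ad(k_n)\eta_n(z)=\nu$.  Put
$$x_n=k_nu_n(z),\qquad q_n=k_{n+1}\gamma_n(z)k_n^{-1}.$$
Then $q_n\in Q_\nu$, $q_n\to e^{-i\nu}$ and $x_{n+1}=q_nx_n$.  The
points $x_n$ converge to the critical point $x=u_\infty(z)$ of
$\lan\Phi,\nu\ran$.  Let $Y$ be the stable manifold, for the flow
$e^{-is\nu}$, of the critical component containing $x$.  It is
$Q_\nu$-invariant, because for $q\in Q_\nu$ the elements
$e^{-is\nu}qe^{is\nu}$ converge to a point of the connected group
$G_\nu$.

Choose coordinates $(y',y'')$ near $x$ in which $Y=\{y''=0\}$.  For
$q\in Q_\nu$ near $e^{-i\nu}$ and $x'$ near $x$, invariance of $Y$
gives $y''(qx')=M(q,x')y''(x')$ with $M$ continuous.  The matrix
$M(e^{-i\nu},x)$ is the action of $e^{-i\nu}$ on the normal space of
$Y$, so it strictly expands a suitable norm.  Hence $|y''(x_n)|$ is
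eventually non-decreasing.  Since it tends to zero, $x_n\in Y$ for
large $n$.  This says that
$\lan\Phi(u_n^+(z)),\eta_n(z)\ran=\lan\Phi(x),\nu\ran$, and proves the
claim.  By \eqref{chain} we also obtain $\inf_g\|m(gp)\|=|\nu|$.

\smallskip\noindent{\em Step 3: Uniqueness.}  Let $\eta'$ be any
filtration with $w(\eta')=\|\eta'\|^2=|\nu|^2$.  By \eqref{mw},
\begin{equation} \label{pyth}
\|m(gp)-g\cdot\eta'\|^2\le\|m(gp)\|^2-|\nu|^2,\qquad g\in\cG.
\end{equation}
For $g=g_n$ the right-hand side is $O(n^{-2})$, hence summable.  So
$(g_n\cdot\eta')(z)\to\beta(z)$ for almost all $z$.  In particular
$\eta'$ has type $\nu$.  For such $z$ and all large $n$, both
$(g_n\cdot\eta')(z)$ and $\eta_n(z)$ lie in $D_z$.  As the
$\gamma_n^{-1}$ contract $D_z$, these two sequences coincide.  Thus
$\eta'=\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{strat} (b)]
Invariance under $\cG$ follows from part (a) and Lemma \ref{filtlem}
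(a).  Letting $t\to\infty$ in \eqref{loj} shows that the type of a map
of energy at most $E_0$ lies in the finite set $\cB$.  Suppose that
$p_j\in\cH_\nu$ converge to $p\in\cH_\mu$, and let $g_t$ generate the
flow from $p$.  Since $\tau$ does not increase distances, \eqref{pyth}
gives
$$\|\tau(m(g_tp_j))-\nu\|^2\le\|m(g_tp_j)\|^2-|\nu|^2.$$
Letting $j\to\infty$ and then $t\to\infty$ we obtain
$|\mu-\nu|^2\le|\mu|^2-|\nu|^2$.  That is,
$\lan\mu,\nu\ran\ge|\nu|^2$, and either $\mu=\nu$ or $|\mu|>|\nu|$.
The union of the strata with $|\mu|>|\nu|$ is therefore closed, and
$\cH_\nu$ is closed in its complement.
\end{proof}

\subsection{Dependence on the initial condition}

We compare two flow lines using the distance-decreasing property which
goes back to Donaldson \cite{Do}.

\begin{proof}[Proof of Theorem \ref{strat} (c)]
Let $p'=gp$, with flows $p_t=g_tp$ and $p'_t=g'_tp'$.  Write
$\phi_t=g'_tgg_t^{-1}=k_te^{i\zeta_t}$ with $k_t\in\cK$.  Then
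$p'_t=\phi_tp_t$ and $\partial_t\phi=-im'\phi+i\phi m$.  The function
$ke^{i\zeta}\mapsto\hh|\zeta|^2$ on $G$ is $K$-bi-invariant, and its
derivative at $e^{i\zeta}$ along the left or right translate of $i\xi$
is $\lan\xi,\zeta\ran$.  So \eqref{convex} gives
$$(\partial_t+d^*d)\,\hh|\zeta_t|^2
=-\int_0^1|\cL_{e^{is\zeta_t}p_t}\zeta_t|^2\,ds.$$
By the maximum principle $\zeta_t$ is uniformly bounded.  Moreover the
right-hand side is integrable over $C\times[0,\infty)$.  So for some
sequence $t_j\to\infty$ the $L^2$ length of the path
$e^{is\zeta_{t_j}}p_{t_j}$, which joins $p_{t_j}$ to
$k_{t_j}^{-1}p'_{t_j}$, tends to zero.  By Remark \ref{closed} the
principal parts of $p_\infty$ and $p'_\infty$ are gauge equivalent.

By \eqref{potential}, $\Omega(p'_t)-\Omega(p_t)=d*d\psi_t$ with
$\psi_t$ uniformly bounded.  In the limit, the difference of the
bubbling divisors is the Laplacian of a bounded function.  It is also
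a finite combination of point masses, and so it vanishes.  Thus
$p_\infty$ and $p'_\infty$ are gauge equivalent.

Now \eqref{distlength} and \eqref{finite} give, for all $p\in\cH_\nu$
and $g\in\cG$,
\begin{equation} \label{ness}
\inf_k\dist(gp,kp_\infty)\le c\,\bigl(f(gp)-\hh|\nu|^2\bigr)^{1/4}.
\end{equation}
Here $k$ ranges over gauge transformations of class $H^2$, and $c$
depends only on a bound for $E(gp)$.  This proves the assertion on
minimizing sequences.  If $p_j\to p$ in $\cH_\nu$, apply \eqref{ness}
to $p_j$ with $g=g_t$, and let $j\to\infty$ and then $t\to\infty$.
This proves continuity.
\end{proof}

\subsection{Jordan-H\"older degenerations}

We first give a criterion for a degeneration to leave the limit of the
flow unchanged.  For the Harder-Narasimhan filtration it is an analog
of a result of Ramanan-Ramanathan \cite{RR}.

\begin{proposition} \label{same} {\rm (Degenerations with the same limit)}
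Let $\eta$ be a filtration of $p$ such that
$(m_t,g_t\cdot\eta)\to w(\eta)$ as $t\to\infty$, and let
$\gr_\eta p=(p^+,\delta^+)$.  Then $p_\infty$ is gauge equivalent to
the limit of the flow from $p^+$, with $\delta^+$ added to its
bubbling divisor.
\end{proposition}

\begin{proof}
Let $p\in\cH_\nu$ and $p^+\in\cH_\mu$.  We first show that
$|\mu|\le|\nu|$.  Put $\eta_t=g_t\cdot\eta$, and let
$p_t^+=(B_t,u_t^+)$ be the principal part of $\gr_{\eta_t}p_t$.  By
Lemma \ref{filtlem}, $p_t^+\in\cG p^+$, and both $a_t=A_t-B_t$ and
$\dist(u_t,u_t^+)$ tend to zero in $L^2$.  Let $\sigma_t$ be the
Harder-Narasimhan filtration of $p_t^+$.  By uniqueness it is
preserved by the automorphisms $\exp(s\eta_t)$, so it commutes with
$\eta_t$.  Hence it is pointwise orthogonal to $*d_{B_t}a_t$.  By
\eqref{mw} and \eqref{split},
$$|\mu|^2\le(m(p_t^+),\sigma_t)=(m_t,\sigma_t)+o(1)
\le|\nu|\,|\mu|+o(1),$$
and so $|\mu|\le|\nu|$.

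Let $g'_t$ generate the flow from $p^+$.  Fix $t$ and let
$s\to\infty$.  The maps $g'_te^{-is\eta}p$ converge to
$(g'_tp^+,\delta^+)$; for the area measures this follows from
\eqref{potential}.  The connections converge in $C^\infty$, so the
values of $f$ converge as well.  A diagonal sequence in $\cG p$
therefore converges to the ideal gauged map in the statement, and
along it $f$ tends to $\hh|\mu|^2\le\hh|\nu|^2$.  So the sequence is
minimizing.  Now apply Theorem \ref{strat} (c) and Remark
\ref{closed}.
\end{proof}

Filtrations of weight zero are produced by the normalization argument
of Uhlenbeck-Yau \cite{UY} and Simpson \cite{Sm}, which Mundet
\cite{Mu} adapted to gauged maps.

\begin{proposition} \label{step} {\rm (The inductive step)}
Let $p\in\cH$, and let $\fs\subset\ker\cL_p$ be an abelian subalgebra
which contains the Harder-Narasimhan filtration $\beta$ of $p$ (zero,
if $p$ is semistable).  Then one of the following holds.
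\begin{enumerate}
\item The orbit $\cG p$ contains a critical point of $f$.
\item There is a filtration $\eta\ne0$ of weight zero which commutes
  with $\fs$, is $L^2$-orthogonal to $\fs$, and satisfies the
  hypothesis of Proposition \ref{same}.
\end{enumerate}
\end{proposition}

\begin{proof}
By uniqueness of the flow, $\exp(\fs)$ fixes $p_t$ and commutes with
$m_t$ and $g_t$.  So $g_t\cdot\beta=\beta$, and $m_t\to\beta$ in $L^2$
by \eqref{pyth}.  For $\sigma\in\fs$ the pairing $(m_t,\sigma)$ is
constant by \eqref{flow}, and so equals $(\beta,\sigma)$.  Write
$$h_t=g_te^{it\beta}=k_te^{-i\zeta_t},\qquad k_t\in\cK.$$
Then $h_tp=p_t$ and $(\partial_th_t)h_t^{-1}=-i(m_t-\beta)$, and
$k_t,\zeta_t$ commute with $\fs$.  On the centralizer of $\sigma(z)$
the map $ke^{-i\zeta}\mapsto\lan\zeta,\sigma(z)\ran$ is a homomorphism
to $\R$.  Hence
$\frac{d}{dt}(\zeta_t,\sigma)=(m_t-\beta,\sigma)=0$, and $\zeta_t$ is
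orthogonal to $\fs$.  Since $m_t$ is uniformly bounded, \eqref{convex}
gives $d^*d|\zeta_t|^2\le c|\zeta_t|$.  The mean value inequality then
gives
\begin{equation} \label{sup}
\|\zeta_t\|_{L^\infty}\le c\,(1+\|\zeta_t\|).
\end{equation}

Suppose that $\|\zeta_t\|$ is bounded.  In a faithful representation
$h_t$ and $h_t^{-1}$ are uniformly bounded, and
$\dbar_{A_0}h_t=-(A_t-A_0)^{0,1}h_t$ is bounded in $L^4$.  So $h_t$ is
bounded in $W^{1,4}$.  A subsequence converges to a complex gauge
transformation which carries $p$ to $(A_\infty,u_\infty)$.  Compose it
with a gauge transformation making this pair smooth.  The composite is
smooth by elliptic regularity, so (a) holds.

Otherwise choose $t_j\to\infty$ with $R_j=\|\zeta_{t_j}\|\to\infty$.
The sections $\xi_j=\zeta_{t_j}/R_j$ are uniformly bounded by
\eqref{sup}.  For a bounded section $\xi$ of class $H^1$ put
$$N_s(\xi)=2\|\Ad(e^{-is\xi})\dbar_A\xi\|^2
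+\|L_{e^{-is\xi}u}\xi\|^2.$$
For smooth $\xi$ this equals $\|\cL_{e^{-is\xi}p}\xi\|^2$.  Since
$\Ad(k_{t_j})\xi_j$ is orthogonal to $\beta$,
$$\int_0^{R_j}N_s(\xi_j)\,ds
=(m_0,\xi_j)-(m_{t_j}-\beta,\Ad(k_{t_j})\xi_j)=(m_0,\xi_j)+o(1).$$
The range $s\le1$ of the integral bounds $\xi_j$ in $H^1$.  A
subsequence converges weakly in $H^1$, strongly in $L^2$ and almost
everywhere to a bounded section $\eta$ of norm one.  It commutes with
$\fs$ and is orthogonal to $\fs$.  By lower semicontinuity and Fatou's
lemma,
\begin{equation} \label{fatou}
\int_0^\infty N_s(\eta)\,ds\le(m_0,\eta).
\end{equation}
Finiteness of the integral forces $\dbar_A\eta\in\fn_\eta$ almost
everywhere.  Every invariant polynomial of $\eta$ is then weakly
holomorphic, hence constant, so $\eta$ has constant conjugacy class.
In a faithful representation $\eta$ defines a flag of weakly
holomorphic subbundles.  These are smooth by the regularity theorem of
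\cite{UY}, since $C$ is a curve.  Thus $\eta$ is a filtration, and
$w(\eta)\ge0$ by \eqref{weight} and \eqref{fatou}.

Finally, $g_t$ and $\eta$ commute with $\beta$.  So at each point
$g_t\cdot\eta$ is conjugate to $\eta$ by the centralizer of $\beta$ in
$K$, and $(\beta,g_t\cdot\eta)=(\beta,\eta)=0$.  By \eqref{mw},
$$0\le w(\eta)\le(m_t,g_t\cdot\eta)=(m_t-\beta,g_t\cdot\eta)\to0.$$
This proves (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{graded}]
If $p$ is semistable we begin with $p$ and $\fs=0$.  Otherwise let
$\eta_1$ be its Harder-Narasimhan filtration, of type $\nu$.  It
satisfies the hypothesis of Proposition \ref{same}, by \eqref{mw} and
the fact that $\|m_t\|\to|\nu|$.  So the principal part $p^1$ of
$\gr_{\eta_1}p$ lies in $\cH_\nu$.  As $\eta_1$ is a filtration of
$p^1$ of weight $|\nu|^2$, it is the Harder-Narasimhan filtration of
$p^1$.  In this case we begin with $p^1$ and $\fs=\R\eta_1$.

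Now apply Proposition \ref{step} repeatedly.  Whenever case (b)
occurs, replace the gauged map by the principal part of its associated
graded, and replace $\fs$ by $\fs\oplus\R\eta$.  By Proposition
\ref{same} the stratum is unchanged.  The pairing $(m,\beta)$ is
constant along the degeneration, since $\cL\beta=0$ there.  So $\beta$
is still the Harder-Narasimhan filtration, and Proposition \ref{step}
applies again.

The elements of $\fs$ are commuting parallel sections, so
$\dim\fs\le\rank K$.  Hence case (a) occurs after a total of
$r\le\rank K$ degenerations.  Let $p'\in\cG p^r$ be a critical point.
By Theorem \ref{strat} (c) the flow from $p^r$ converges to $(p',0)$,
up to gauge equivalence.  Applying Proposition \ref{same} to each of
the $r$ degenerations completes the proof.
\end{proof}

\end{document}
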